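\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace,tcolorbox}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CONGEST}{\ensuremath{\mathsf{CONGEST}}\xspace}
\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}\xspace}
\newcommand{\Basic}{\textsc{Basic}\xspace}
\newcommand{\Pipeline}{\textsc{Pipeline}\xspace}
\newcommand{\Reduce}{\textsc{Reduce}\xspace}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
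\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\myparagraph}[1]{\par\smallskip\noindent\textbf{#1}}

\title{Distributed Coloring of Triangle-Free Graphs:\\
Tight Bounds with and without Bandwidth Limitations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Triangle-free graphs of maximum degree $\Delta$ can be colored with $O(\Delta/\log\Delta)$ colors, and computing such a coloring is a standard test for the distributed Lov\'asz Local Lemma. In terms of the number $n$ of nodes, the fastest known algorithms take $O(\log n)$ rounds, even with unbounded messages. The best known randomized lower bound is $\Omega(\log\log n)$.

We show that the randomized complexity of the problem is $\Theta(\log n/\log\log n)$, both in the LOCAL model and in the CONGEST model. More generally, for $1\le k\le c\log\Delta$ with a constant $c>0$, we give a CONGEST algorithm that uses $\Delta/k$ colors and $O(k/\log\log\Delta)+\poly\log\log n$ rounds. We prove that $\Omega(k/\log\log\Delta)$ rounds are necessary in LOCAL, already on graphs with $\poly\Delta$ nodes.
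\end{abstract}

\tableofcontents

\section{Introduction}
A theorem of Johansson \cite{Joh96} states that every triangle-free graph of maximum degree $\Delta$ can be colored with $O(\Delta/\log\Delta)$ colors. Molloy \cite{Mol19} lowered the bound to $(1+o(1))\Delta/\ln\Delta$, and the order of magnitude is optimal \cite{Bol78}. Johansson's proof colors the graph in many small random steps and applies the Lov\'asz Local Lemma (LLL) to each of them. For this reason the problem has become one of the main tests for distributed LLL algorithms.

Much of the progress on it has come from making each LLL application cheaper. Pettie and Su \cite{PS15} compute a $\Delta/k$-coloring, for $k\le(\frac14-\eps)\ln\Delta$, with roughly $k$ applications. With the LLL algorithm of \cite{CPS17} this takes $O(\log n)$ rounds with large messages. Halld\'orsson, Maus, and Peltonen \cite{HMP24} developed LLL solvers for small messages and used them to color triangle-free graphs in $\poly\log\log n$ rounds, with $(1-10^{-7})\Delta$ colors. Davies-Peck and Zhang \cite{DZ26} brought the algorithm of Pettie and Su down to $O(k)+\poly\log\log n$ rounds, again with large messages. Most recently, Flin, Ghaffari, Halld\'orsson, Maus, and Nolin \cite{FGHMN26} solved every LLL with a polynomial criterion in $\poly\log\log n$ rounds with large messages.

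Two questions remain. Can a fast algorithm reach Johansson's bound with small messages? And is the dependence on $k$ inherent, or can $O(\Delta/\log\Delta)$ colors be reached in $\poly\log\log n$ rounds, as $\Delta+1$ colors can?

\begin{tcolorbox}
We answer both questions. Coloring triangle-free graphs with $O(\Delta/\log\Delta)$ colors takes $\Theta(\log n/\log\log n)$ randomized rounds, with or without bandwidth limitations (formal statement in Corollary~\ref{cor:main}).
\end{tcolorbox}

\myparagraph{\LOCAL and \CONGEST model \cite{Lin92,Pel00}.}
The $n$-node input graph is also the communication network. Each node has a unique $O(\log n)$-bit ID and private random bits, and it knows $n$ and a bound $\Delta$ on the degrees. In every synchronous round it may send one message to each neighbor. Messages are unrestricted in \LOCAL and have $O(\log n)$ bits in \CONGEST.

\myparagraph{Example (a single color class).}
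Every $\Delta/k$-coloring contains an independent set of density at least $k/\Delta$. One round of random trials finds an independent set of density $\Omega(1/\Delta)$. In a triangle-free graph one can repeat such trials about $\log\Delta$ times and gain $\Omega(1/\Delta)$ each time, which explains the term $O(k)$ above. We show that the best possible gain per round is $\Theta(\log\log\Delta/\Delta)$ (see Remark~\ref{rem:tree}).

\subsection{Our Contribution: Coloring with Small Messages}
\begin{tcolorbox}
First, for $1\le k\le c\log\Delta$, we color triangle-free graphs with $\Delta/k$ colors in $O(k/\log\log\Delta)+\poly\log\log n$ rounds of \CONGEST (formal statement in Theorem~\ref{thm:upper}).
\end{tcolorbox}
To our knowledge this is the first algorithm, in either model, that uses $O(\Delta/\log\Delta)$ colors and $o(\log n)$ rounds for all $\Delta$. Within the $\poly\log\log n$ rounds of \cite{HMP24}, it uses $O(\Delta/\log\Delta+\Delta/(\log\log n)^a)$ colors for any constant $a$. Our constant $c$ is small. For $c\log\Delta<k\le(\frac14-\eps)\ln\Delta$, we do not improve on the \LOCAL algorithms of \cite{PS15,DZ26}.

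\subsection{Our Contribution: A Matching Lower Bound}
\begin{tcolorbox}
Second, coloring triangle-free graphs with $\Delta/k$ colors requires $\Omega(k/\log\log\Delta)$ rounds of randomized \LOCAL, already for $n=\poly\Delta$ (formal statement in Theorem~\ref{thm:lower}).
\end{tcolorbox}
Thus faster LLL solvers cannot bring Johansson's theorem to $\poly\log\log n$ rounds. In view of \cite{FGHMN26}, an algorithm for it that consists of constant-locality LLLs with a polynomial criterion has to solve $\log n/\poly\log\log n$ of them one after another. Our proof also shows that maximal independent set (MIS) requires $\Omega(\log n/\log\log n)$ rounds on triangle-free graphs.

\subsection{Further Related Work}
Grable and Panconesi \cite{GP00} began the study of distributed $\Delta/k$-coloring, for regular graphs of large degree. For general graphs, $\poly\log\log n$ rounds of \CONGEST suffice for $\Delta+1$ colors \cite{HKMT21} and for Brooks' bound of $\Delta$ colors \cite{HM24}. Coloring trees with $\Delta$ colors requires $\Omega(\log_\Delta\log n)$ randomized rounds \cite{BFH16} and $\Omega(\log_\Delta n)$ deterministic rounds \cite{CKP19}. So our additive term cannot be dropped for small $\Delta$, but these bounds give nothing for $\Delta=n^{\Omega(1)}$. Rahman and Vir\'ag \cite{RV17} determined the asymptotic density of local independent sets in regular trees when the radius is unrestricted.

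\textit{Lower bound techniques:}
The work closest to our lower bound is the recent $\Omega(\log n/\log\log n)$ bound of Khoury and Schild \cite{KS26} for MIS in general graphs. They replace each node of a high-girth graph of small degree by a large clique and each edge by a dense random bipartite graph. They then bound the probability that a clique is occupied by distributing entropy over the branches of the tree, in the spirit of \cite{BGH19}. We follow them in blowing up a skeleton of small degree and in this use of entropy, and Theorem~\ref{thm:density} has the same form as their occupancy bound. Their argument uses that a clique contains at most one node of an independent set. A triangle-free gadget contains polynomially many, with arbitrary correlations, so we need a different instance and a different proof.

\textit{Algorithmic techniques:}
Weights that are preserved in expectation and controlled through their entropy go back to Johansson (see \cite{MR02}). Martinsson \cite{Mar25} used a sequential process of this kind for fractional coloring. Khoury and Schild \cite{KS25} showed that MIS algorithms can make superconstant progress per round on graphs of girth at least seven, saving a factor $\log\log^*\Delta$. We also use lists defined by polynomials \cite{Lin92}, shattering \cite{Beck91,BEPS16}, and parallel repetition on small components \cite{Gha19,HMN22,HMP24}.

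\myparagraph{Notation.}
We write $\log$ for the binary logarithm, $x^+=\max\{x,0\}$, and $0\log0=0$. The set of neighbors of $v$ is $N(v)$. \emph{With high probability} (w.h.p.) means with probability $1-n^{-a}$ for an arbitrary constant $a$ that is fixed in advance. Other constants may depend on $a$.

\subsection{Outline of the rest of the paper}
Section~\ref{sec:def} defines the objects behind the lower bound. Section~\ref{sec:overview} states the results and sketches the proofs. Section~\ref{sec:is} computes large independent sets, Section~\ref{sec:partial} turns them into a partial coloring, and Section~\ref{sec:post} completes the coloring. Sections~\ref{sec:density} and~\ref{sec:lower} prove the lower bounds and can be read independently of the algorithm. Appendix~\ref{app} states the known results that we use.

\section{Block Systems and Local Rules (Definitions)}\label{sec:def}
\begin{definition}[block system]
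A \emph{block system} $\pi$ consists of maps $\pi_1,\dots,\pi_D:[m]\to[B]$. Its \emph{blocks} are the sets $\pi_i^{-1}(\beta)$. The \emph{overflow} of a set $S\subseteq[m]$ is
\[
\ov(S)=\sum_{i\in[D]}\sum_{\beta\in[B]}\big(|S\cap\pi_i^{-1}(\beta)|-2\big)^+ .
\]
\end{definition}

A \emph{skeleton} is a $D$-regular graph $H$ whose edges have \emph{directions} in $[D]$, such that every node has one edge of each direction. Given a graph $Q$ on $[m]$, we define the graph $G(H,Q,\pi)$ on $V(H)\times[m]$ as follows. Each \emph{cloud} $\{a\}\times[m]$ induces a copy of $Q$. For each edge $ab$ of $H$ with direction $i$, we join $(a,u)$ to $(b,v)$ if $\pi_i(u)=\pi_i(v)$.

Let $\T$ be the skeleton that is an infinite tree. For any two nodes of $\T$, exactly one direction-preserving automorphism maps the first to the second. We use it to identify their neighborhoods. The nodes of $\T$ carry independent, identically distributed \emph{labels}.

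\begin{definition}[rule]
An \emph{$R$-rule} assigns a set $I_a\subseteq[m]$ to each node $a$ of $\T$ by applying one measurable function, the same for all $a$, to the labels at distance less than $R$ from $a$. The rule is \emph{feasible} if $\pi_i(I_a)\cap\pi_i(I_b)=\emptyset$ always holds for every edge $ab$, where $i$ is its direction.
\end{definition}

A rule that always selects an independent set of $G(\T,Q,\pi)$ is feasible, and $|I_a|$ is then at most the independence number of $Q$.

\section{Technical Overview \& Technical Contributions}\label{sec:overview}
\subsection{Coloring with Small Messages}
\begin{theorem}\label{thm:upper}
There is a constant $c>0$ such that for all $\Delta$ and $1\le k\le c\log\Delta$, a randomized \CONGEST algorithm w.h.p.\ colors any $n$-node triangle-free graph of maximum degree at most $\Delta$ with at most $\Delta/k$ colors in $O(k/\log\log\Delta)+\poly\log\log n$ rounds.
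\end{theorem}

Consider one color class in a graph of degree $d$. In Johansson's method, a node loses its weight when a neighbor claims the color. Otherwise it is compensated by an amount that depends on all neighboring weights. We make the compensation random, so that weights are never communicated.

$\blacktriangleright$ A node sends a \emph{claim} with probability proportional to its weight, and a \emph{bonus} with the same probability. A claim sets the weights of its neighbors to zero and a bonus doubles them. After $k$ steps, each node has made an uncontested claim with probability $\Omega(k/d)$. $\blacktriangleleft$

To save a factor $L=\Theta(\log\log d)$, we use this process on two levels.

$\blacktriangleright$ Every step launches a \emph{generation} of candidates that induce a graph of degree $\Lambda=4^L$. A generation needs $L$ steps to pick its winners, and it contributes density $\Omega(L/d)$. Later generations do not wait for it. They avoid all its candidates while it is pending, and only its winners afterwards. $\blacktriangleleft$

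Avoiding all candidates of a generation costs $O(\Lambda)$ entropy, out of a budget of $O(\log d)$. This is affordable because the cost is refunded when the generation finishes, and at most $L$ generations are pending at any time.

We run all colors in parallel, with lists chosen so that each edge carries $O(1)$ of them. If $\Delta\ge\log^4n$, then w.h.p.\ nothing goes wrong. Otherwise the failed nodes form small components. We color these with fresh colors, so no decision is ever retracted.

\subsection{The Lower Bound}
\begin{theorem}\label{thm:lower}
There is a constant $c'>0$ such that the following holds for all sufficiently large $\Delta$ and all $n\ge\Delta^{15}$. Consider a $T$-round randomized \LOCAL algorithm that succeeds with probability at least $1/2$ on all $n$-node triangle-free graphs of maximum degree $\Delta$.
\begin{enumerate}
\item If it colors from a palette of at most $\Delta/k$ colors, where $1\le k\le\log\Delta$, then $T\ge c'k/\log\log\Delta-2$.
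\item If it computes an MIS, then $T\ge c'\log\Delta/\log\log\Delta-2$.
\end{enumerate}
\end{theorem}

A $\Delta$-regular tree of depth $T$ has about $\Delta^T$ nodes, which is too many. We use a graph $G(H,Q,\pi)$ whose skeleton has degree $D=\poly\log\Delta$, and we view a color class as a feasible rule.

$\blacktriangleright$ Reveal the labels around a cloud layer by layer. A node is \emph{decided} once its conditional probability of being selected reaches $\eps=1/\poly\log\Delta$. Consider the selected nodes that are decided at time $t$. Before time $t$ their probabilities are so small that their neighbors cannot afford to avoid them, so their conflicts survive. After time $t$ each has only $\ln(1/\eps)$ entropy left, which resolves $O(\log(1/\eps))$ conflicts. Hence these nodes have density $O(\log(1/\eps)/\Delta)$, and there are only $O(T)$ values of $t$. $\blacktriangleleft$

Small overflow lets us treat each block essentially as a single node, however the selections within a cloud are correlated.

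\begin{corollary}\label{cor:main}
For every sufficiently large constant $C$, coloring $n$-node triangle-free graphs of maximum degree $\Delta\ge2$ with $C\Delta/\log\Delta$ colors has worst-case randomized complexity $\Theta(\log n/\log\log n)$, both in \LOCAL and in \CONGEST.
\end{corollary}
\begin{proof}
Let $C\ge\max\{1,2/c\}$. If $\log\Delta<C/2$, then $\Delta+1$ colors are available and Theorem~\ref{thm:greedy} applies. Otherwise use Theorem~\ref{thm:upper} with $k=\max\{1,\log\Delta/C\}$. For the lower bound, use Theorem~\ref{thm:lower} with $\Delta=\lfloor n^{1/15}\rfloor$ and $k=\log\Delta/C$.
\end{proof}

\section{Large Independent Sets}\label{sec:is}
In this section the graph is triangle-free with maximum degree at most $d$, and $k$ is an integer with $1\le k\le\frac12\log d$. We use the following identities several times. Let $\sigma_u\in\{-1,0,1\}$ be independent with $\Pr(\sigma_u=1)=\Pr(\sigma_u=-1)=p_u$, and let $Y=\prod_u(1+\sigma_u)$. Then
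\begin{equation}\label{eq:signs}
\E[Y]=1,\qquad \E[Y\log Y]=\sum_u\E[(1+\sigma_u)\log(1+\sigma_u)]=2\sum_up_u .
\end{equation}

\subsection{The Basic Process}
\myparagraph{Algorithm \Basic$(d,k)$:} Every node starts with weight $w_v=1$. In each of $k$ steps, every node $v$ does the following.
\begin{itemize}
\item \textbf{Signal:} Let $p_v=w_v/(8d)$ if $w_v\le2^k$, and $p_v=0$ otherwise. Draw $\sigma_v\in\{-1,0,1\}$, where $-1$ and $1$ have probability $p_v$ each, and send it to all neighbors.
\item \textbf{Join:} Join $I$ if $\sigma_v=-1$ and no neighbor drew $-1$.
\item \textbf{Update:} Multiply $w_v$ by $\prod_{u\in N(v)}(1+\sigma_u)$.
\end{itemize}

\begin{lemma}\label{lem:basic}
The set $I$ is independent, and $k/(64d)\le\Pr(v\in I)\le k/(8d)$ for every node $v$. Moreover, there are random variables $\phi_t(v)\in[0,1]$ for $0\le t\le k$, determined by the first $t$ steps, with the following properties.
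\begin{enumerate}
\item $\phi_0(v)\ge k/(64d)$ and $\phi_k(v)=\One(v\in I)$.
\item Given the first $t$ steps, $\phi_{t+1}(v)$ has expectation at least $\phi_t(v)$, and it depends only on the signals drawn within distance $2$ of $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Neighbors never join in the same step. Once a node joins, its neighbors have weight zero forever. So $I$ is independent. By \eqref{eq:signs} we always have $\E[w_v]=1$, which gives the upper bound on $\Pr(v\in I)$. The lower bound follows from properties 1 and 2, which we now prove. Let
\[
f=w_v-\frac{w_v\log w_v}{k}-\frac1{2d}\sum_{u\in N(v)}w_vw_u ,
\]
evaluated after step $t$. Nonzero weights are at least $1$. Hence $f\le w_v$, and $f>0$ implies $w_v<2^k$ and $\sum_{u\in N(v)}w_u<2d$. In particular, $f\le2^k$. Define
\[
\phi_t(v)=1\ \text{ if $v$ has joined by step $t$},\qquad
\phi_t(v)=\frac{k-t}{32d}\,f^+\ \text{ otherwise}.
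\]
The second expression is at most $1/32$, since $k2^k\le d$. Initially $f\ge1/2$, so property 1 holds. The locality claim is clear from the definition.

Condition on the first $t<k$ steps. If $v$ has joined or $f\le0$, then $\phi_{t+1}(v)\ge\phi_t(v)$. Otherwise $p_v=w_v/(8d)$ and $\sum_{u\in N(v)}p_u\le1/4$, so $v$ joins in the next step with probability at least $3w_v/(32d)$. Let $\tilde f$ be the value of $f$ after that step. For $u\in N(v)$, the sets $N(u)$ and $N(v)$ are disjoint because there are no triangles. So by \eqref{eq:signs}, the step preserves the expectations of $w_v$ and $w_vw_u$, and it increases that of $w_v\log w_v$ by at most $w_v/2$. Thus $\E[\tilde f]\ge f-w_v/(2k)$. Since
$\phi_{t+1}(v)\ge\frac{k-t-1}{32d}\tilde f+\frac12\One(v\text{ joins})$ and $w_v\ge f$, we obtain
\[
\E[\phi_{t+1}(v)]\ge\frac{k-t-1}{32d}f-\frac{w_v}{64d}+\frac{3w_v}{64d}\ge\frac{k-t}{32d}f=\phi_t(v).\qedhere
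\]
\end{proof}

\subsection{Pipelining}
Let $d$ be sufficiently large, and set $L=\lfloor\frac14\log\log d\rfloor$, $\Lambda=4^L\le\sqrt{\log d}$, and $T=\lceil k/L\rceil$.

\myparagraph{Algorithm \Pipeline$(d,k)$:} There are generations $t=1,\dots,T$. In generation $t$, each node $v$ sends its neighbors an early signal $\zeta^t_v$ and a late signal $\xi^t_v$.
\begin{itemize}
\item \textbf{Weight:} Compute $w^t_v=\prod_{1\le s<t}Y^{s,t}_v$, where
\[
Y^{s,t}_v=\prod_{u\in N(v)}(1+\xi^s_u)\ \text{ if }s\le t-L,\qquad
Y^{s,t}_v=\prod_{u\in N(v)}(1+\zeta^s_u)\ \text{ if }s>t-L .
\]
\item \textbf{Early signal:} Let $p^t_v=\Lambda w^t_v/(8d)$ if $w^t_v\le\sqrt d$, and $p^t_v=0$ otherwise. Draw $\zeta^t_v\in\{-1,0,1\}$, where $-1$ and $1$ have probability $p^t_v$ each. The nodes with $\zeta^t_v=-1$ are the \emph{candidates}.
\item \textbf{Competition:} A candidate is \emph{admitted} if at most $\Lambda$ of its neighbors are candidates of generation $t$. Run \Basic$(\Lambda,L)$ on the graph induced by the admitted nodes. The nodes in its output are the \emph{winners}.
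\item \textbf{Late signal:} Each winner draws $\xi^t_v\in\{-1,1\}$ uniformly, and all other nodes set $\xi^t_v=0$. The nodes with $\xi^t_v=-1$ join $I$.
\end{itemize}

\begin{lemma}\label{lem:pipe}
\Pipeline$(d,k)$ can be run in $O(k/\log\log d+\log\log d)$ rounds with messages of $O(\log\log d)$ bits. The set $I$ is independent, and $\Pr(v\in I)\ge k/(2^{11}d)$ for every node $v$.
\end{lemma}
\begin{proof}
Divide time into slots of $O(1)$ rounds, and run generation $t$ in slots $t,\dots,t+L-1$. When it starts, all signals in the definition of $w^t_v$ have been sent. At most $L$ generations run at once, each with $O(1)$-bit messages. This gives the stated costs.

The winners of one generation are independent. If $u$ joins in generation $s$, then $\zeta^s_u=\xi^s_u=-1$, so $w^t_v=0$ for all $v\in N(u)$ and $t>s$. Hence $I$ is independent.

\emph{Moments of the weights.} No generation depends on a later one, so we may expose them in order. Let $\cG_s$ denote the complete outcome of generations $1,\dots,s-1$. Averaging first over the late signals and then over the early ones gives, for all node sets $A$ and $A'$,
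\[
\E\Big[\prod_{u\in A}(1+\zeta^s_u)\prod_{u\in A'}(1+\xi^s_u)\ \Big|\ \cG_s\Big]=1 .
\]
Adjacent nodes have disjoint neighborhoods. Applying this identity to one generation after another, from the last to the first, therefore shows for $u\in N(v)$ and $s\le t$ that
\begin{equation}\label{eq:moments}
\E[w^t_v]=1,\qquad \E\big[Y^{1,t}_v\cdots Y^{s-1,t}_v\cdot w^s_u\big]=1 .
\end{equation}
The case $s=t$ reads $\E[w^t_vw^t_u]=1$.

\emph{Entropy.} Fix $v$ and $t$, and write $Y_s=Y^{s,t}_v$. Expanding the logarithm and averaging out the later factors gives
\[
\E[w^t_v\log w^t_v]=\sum_{s<t}\E\big[Y_1\cdots Y_{s-1}\cdot\E[Y_s\log Y_s\mid\cG_s]\big].
\]
If $s>t-L$, then by \eqref{eq:signs} the inner expectation is $2\sum_{u\in N(v)}p^s_u\le\frac{\Lambda}{4d}\sum_{u\in N(v)}w^s_u$. If $s\le t-L$, we apply \eqref{eq:signs} conditioned on the winners. The inner expectation is then the expected number of winners in $N(v)$. By Lemma~\ref{lem:basic}, this is at most $\frac{L}{8\Lambda}\sum_{u\in N(v)}p^s_u\le\frac{L}{64d}\sum_{u\in N(v)}w^s_u$. With \eqref{eq:moments} and $TL\le\log d$, we get
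\[
\E[w^t_v\log w^t_v]\le\frac{L\Lambda}{4}+\frac{TL}{64}\le\frac{\log d}{16}.
\]
As $w^t_v\log w^t_v\ge0$, it follows that $\E[w^t_v\One(w^t_v>\sqrt d)]\le1/8$.

\emph{Joining.} Given $\cG_t$, Markov's inequality shows that $v$ is admitted in generation $t$ with probability at least $p^t_v(1-\sum_{u\in N(v)}p^t_u/\Lambda)$. By the last bound and \eqref{eq:moments}, the expectation of this is at least $\frac{\Lambda}{8d}(1-\frac18-\frac18)$. An admitted node joins with probability at least $L/(128\Lambda)$, by Lemma~\ref{lem:basic}. So $v$ joins in generation $t$ with probability at least $3L/(2^{12}d)$. Given $\cG_{t+1}$, it is a candidate in some later generation with probability at most $T\Lambda/(8\sqrt d)\le1/3$. Summing over the last generation in which $v$ joins gives $\Pr(v\in I)\ge TL/(2^{11}d)\ge k/(2^{11}d)$.
\end{proof}

\section{Partial Coloring and Shattering}\label{sec:partial}
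Let $G$ be triangle-free with maximum degree at most $\Delta$, where $\Delta$ is sufficiently large. Let $k$ be an integer with $1\le k\le\frac1{10}\log\Delta$. We assume that a proper \emph{base coloring} with at most $\Delta^3$ colors is given (Theorem~\ref{thm:greedy}).

\myparagraph{Algorithm \Reduce$(\Delta,k)$:} Initially all nodes are \emph{active}. A node becomes inactive when it is colored or \emph{fails}. There are phases $j=0,\dots,\lceil\log k\rceil-1$. In phase $j$ let
\[
d=\Delta/2^j,\qquad \kappa=\lceil k2^{-j/2}\rceil,\qquad g=\lceil\sqrt\Delta\rceil,\qquad d'=2d/g,\qquad d''=30d'/q,
\]
where $q$ is a prime with $2^{19}d'/\kappa\le q^2\le2^{21}d'/\kappa$. Since $d\ge\Delta/k$, both $q$ and $d''$ are at least $\Delta^{1/5}$. Hence $\kappa\le\frac12\log d''$, and we can assign distinct polynomials of degree at most $14$ over $\mathbb F_q$ to the base colors. Let $P_v$ be the polynomial of $v$. The active nodes do the following.
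\begin{itemize}
\item \textbf{Groups (Step 1):} Each node joins one of $g$ groups uniformly at random. It fails if it has more than $d'$ neighbors in some group.
\item \textbf{Lists (Step 2):} Each group receives a fresh palette, identified with $\mathbb F_q^2$. The list of $v$ is $\{(x,P_v(x)):x\in\mathbb F_q\}$, in the palette of its group. Node $v$ \emph{keeps} the colors of its list that occur in the lists of at most $d''$ active neighbors.
\item \textbf{Coloring (Step 3):} For each color independently, run \Basic$(d'',\kappa)$ or \Pipeline$(d'',\kappa)$ on the nodes that keep it. A node that joins at least one of these independent sets takes one of the corresponding colors.
\item \textbf{Check (Step 4):} A node that is still active fails if it has more than $d/2$ active neighbors.
\end{itemize}
The nodes that are active after the last phase are \emph{leftover}. Depending on the choice in Step 3, we speak of the \emph{basic} or the \emph{pipelined} version.

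\begin{lemma}\label{lem:reduce}
\Reduce$(\Delta,k)$ always computes a proper partial coloring with $O(\Delta/k)$ colors, and the leftover nodes induce a graph of maximum degree at most $\Delta/k$. Each node fails with probability at most $\exp(-\Delta^{1/3})$. Messages have $O(\log\Delta)$ bits. The basic version takes $O(k)$ rounds, and the pipelined version takes $O(k/\log\log\Delta+(\log\log\Delta)^2)$ rounds.
\end{lemma}
\begin{proof}
By Step 4, the active nodes induce maximum degree at most $\Delta/2^j$ after $j$ phases. Phase $j$ uses $gq^2=O(d/\kappa)=O(2^{-j/2}\Delta/k)$ colors, and each color class is independent. Two adjacent nodes share at most $14$ list colors, and they can compute these from their groups and base colors. So each edge takes part in at most $14$ executions in Step 3. The round bounds follow because the values $\kappa$ sum to $O(k)$ and there are $O(\log\log\Delta)$ phases.

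Let $p_0=\exp(-\Delta^{0.4})$, and condition on the earlier phases. By the Chernoff bound, a node fails in Step 1 with probability at most $g\exp(-d/(3g))\le p_0$. Now condition on Step 1 as well. Each node discards at most $14d'/d''\le q/2$ colors. By Lemmas~\ref{lem:basic} and~\ref{lem:pipe}, it stays uncolored with probability at most
\begin{equation}\label{eq:uncolored}
\Big(1-\frac{\kappa}{2^{11}d''}\Big)^{q/2}\le\exp\Big(-\frac{\kappa q^2}{60\cdot2^{11}d'}\Big)\le\frac18 .
\end{equation}
For a node that survived Step 1, the number of active neighbors after Step 3 is a sum of $g$ independent variables in $[0,d']$, one for each group. Its mean is at most $d/8$. By Hoeffding's inequality, it exceeds $d/2$ with probability at most $\exp(-9g/128)\le p_0$. A union bound over the phases finishes the proof.
\end{proof}

Whether a node fails depends on randomness up to distance $\Theta(k)$. The usual shattering lemma would therefore only give components of size $\Delta^{O(k)}\log n$. The variables $\phi_t$ let us blame each failure on a single step within constant distance. We argue step by step, since independence in shattering proofs needs care \cite{GHMN26}.

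\begin{lemma}[shattering]\label{lem:shatter}
In the basic version, w.h.p.\ every connected component of failed nodes has $O(\Delta^7\log n)$ nodes.
\end{lemma}
\begin{proof}
Divide the execution into $\tau=O(k)$ \emph{stages}. Step 1 of a phase is one stage, and so is each of the $\kappa$ steps of \Basic, taken for all colors together. In a stage of the first kind, call $v$ \emph{unlucky} if it fails there. For a node $v$ that is active after Step 1, let
\[
\Psi_t(v)=\sum_{u}\ \prod_{\chi\text{ kept by }u}\big(1-\phi^\chi_t(u)\big).
\]
Here $u$ ranges over the neighbors of $v$ that are active after Step 1, and $\phi^\chi_t$ comes from Lemma~\ref{lem:basic} for color $\chi$. As in \eqref{eq:uncolored} we have $\Psi_0(v)\le d/8$, and $\Psi_\kappa(v)$ is the number of active neighbors after Step 3. Call $v$ \emph{unlucky} in step $t+1$ of \Basic if $\Psi_{t+1}(v)\ge\Psi_t(v)+3d/(8\kappa)$. Then every failed node is unlucky in some stage.

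Given the past, the factors $1-\phi^\chi_{t+1}(u)$ of different colors are independent and nonnegative. So $\E[\Psi_{t+1}(v)]\le\Psi_t(v)$ by Lemma~\ref{lem:basic}. Also, $\Psi_{t+1}(v)$ is a sum of $g$ independent variables in $[0,d']$. By Hoeffding's inequality, $v$ is unlucky with probability at most $\exp(-9g/(128\kappa^2))\le p_0$.

Thus in every stage, given the past, the event that $v$ is unlucky has probability at most $p_0$ and depends only on the new random choices within distance $3$. Let $X$ be a set of nodes at pairwise distance at least $7$, and assign a stage to each of them. Conditioning on one stage after another shows that all of them are unlucky in their stages with probability at most $p_0^{|X|}$. Hence all nodes of $X$ fail with probability at most $(\tau p_0)^{|X|}$.

A connected set of at least $x\Delta^7$ nodes contains such a set $X$ of size $x$ that is connected in $G^7$. Indeed, balls of radius $6$ have at most $\Delta^7$ nodes, so we can repeatedly add a node at distance exactly $7$ from those already chosen. There are at most $n(e\Delta^8)^x$ connected sets of size $x$ in $G^7$. Since $e\Delta^8\tau p_0\le1/2$, a union bound with $x=\Theta(\log n)$ proves the lemma.
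\end{proof}

\section{Post-shattering in CONGEST}\label{sec:post}
\begin{lemma}\label{lem:post}
Let $n$ and $\Delta\le\log^4n$ be sufficiently large, and let $1\le k\le\frac1{20}\log\Delta$ be an integer. Let $G$ be a triangle-free graph with at most $n$ nodes, maximum degree at most $\Delta$, and components of size $O(\Delta^7\log n)$. Then $G$ can w.h.p.\ be colored with $O(\Delta/k)$ colors in $\poly\log\log n$ rounds with messages of $O(\log n)$ bits.
\end{lemma}
\begin{proof}
All components have at most $N=\lceil\log^{30}n\rceil$ nodes.

\myparagraph{Small degrees: $\Delta<\log^8N$.} We simulate the deterministic algorithm of Theorem~\ref{thm:det} with size bound $N^2$. It takes $\rho=\poly\log N$ rounds of \LOCAL. Compute the decomposition of Theorem~\ref{thm:nd} with $h=2\rho+3$, and number the nodes of each cluster along its tree. The pair (class, number) is a short ID in $[N^2]$, and nodes within distance $2\rho+3$ have different short IDs.

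In short IDs, the edge list of an entire component has $O(\Delta^8\log n\log N)=\log n\cdot\poly\log\log n$ bits. So by flooding, all nodes learn their $\rho$-round views in $\poly\log\log n$ rounds, and they compute their colors from these views. For an edge $uv$, the nodes within distance $\rho+1$ of $u$ or $v$ have distinct short IDs. They induce a legal input in which $u$ and $v$ have the same views as in $G$. Hence $u$ and $v$ get different colors.

\myparagraph{Large degrees: $\Delta\ge\log^8N$.} We split $G$ into parts of proportionally smaller degree, such that each component of a part can be coordinated by one cluster.

Let $C=O(\log N)$ be the number of classes in Theorem~\ref{thm:nd}, let $s=2C$, and compute a decomposition with $h=2s$. Let $V_i$ be the set of nodes in class $i$. The \emph{territory} of a cluster is the set of nodes within distance $s$ of it. Territories of the same class are disjoint. By one breadth-first search per class, each node learns which territories contain it and at what distance, and each cluster extends its tree to its territory.

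A part $j\in[s]$ is \emph{allowed} for $v$ if $\dist(v,V_i)\ne j$ for all $i$. At least $s/2$ parts are allowed for each node. The \emph{$j$-leader} of $v$ is the cluster of smallest class among those at distance less than $j$ from $v$. Suppose $j$ is allowed for two adjacent nodes $u$ and $v$. A cluster at distance less than $j$ from $u$ is at distance at most $j$ from $v$. It is the nearest cluster of its class to $v$, so this distance is in fact less than $j$. By symmetry, $u$ and $v$ have the same $j$-leader.

We use the following selection procedure twice. Run $\Theta(\log n)$ independent trials of an experiment that takes $\poly\log\log n$ rounds with messages of $\poly\log\log n$ bits. Each node records in a bit vector which trials \emph{satisfy} it. Each cluster computes the bitwise AND over its territory and announces a trial that satisfies the entire territory. All of this takes $\poly\log\log n$ rounds. If a trial satisfies each node with probability at least $1-1/(2N)$, then w.h.p.\ every cluster finds such a trial.

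\emph{Splitting.} We treat each class $i$ separately. In a trial, each node of $V_i$ picks an allowed part uniformly at random. A node $v$ is satisfied if every part is picked by at most $12|N(v)\cap V_i|/s+\log(2Ns)$ of its neighbors in $V_i$. By the Chernoff bound, this holds with probability at least $1-1/(2N)$. The nodes of each cluster adopt the trial announced by that cluster. All neighbors of $v$ in $V_i$ lie in one cluster, whose territory contains $v$. Summing over the classes, every part has maximum degree at most
\[
12\Delta/s+C\log(2Ns)\le\Delta':=13\Delta/s .
\]

\emph{Coloring.} We have $\Delta'\ge\sqrt\Delta\ge\log^4N$, and so $k\le\frac1{10}\log\Delta'$. Compute a base coloring of each part once. A trial runs the basic version of \Reduce$(\Delta',k)$ on every part, with disjoint palettes for different parts. A node is satisfied unless it fails, and it fails with probability at most $\exp(-\log^{4/3}N)\le1/(2N)$. Each node of part $j$ adopts the trial announced by its $j$-leader. Then no node has failed, and adjacent nodes of the same part use the same trial. So the partial coloring is proper, and the leftover nodes of each part induce maximum degree at most $\Delta'/k$. We color them by Theorem~\ref{thm:greedy}, with fresh colors for each part. In total we use $s\cdot O(\Delta'/k)=O(\Delta/k)$ colors.
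\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
It suffices to use at most $A\Delta/k$ colors for some constant $A$, for sufficiently large $\Delta$ and integers $1\le k\le\frac1{20}\log\Delta$. The theorem then follows by replacing $k$ with $\lceil Ak\rceil$ and choosing $c$ small, since $1\le c\log\Delta$ forces $\Delta$ and $n$ to be large.

Compute a base coloring. If $\Delta>\log^4n$, run the pipelined version of \Reduce$(\Delta,k)$. By Lemma~\ref{lem:reduce}, w.h.p.\ no node fails. Otherwise run the basic version, which takes $O(\log\log n)$ rounds, and color the failed nodes with fresh colors by Lemmas~\ref{lem:shatter} and~\ref{lem:post}. In both cases, color the leftover nodes with $\lfloor\Delta/k\rfloor+1$ fresh colors by Theorem~\ref{thm:greedy}.
\end{proof}

\section{The Density of Local Rules}\label{sec:density}
In this section we prove the following theorem.

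\begin{theorem}\label{thm:density}
Let $R,M\ge1$ and $K\ge\max\{2,\ln(mD)\}$ be integers with $D\ge2K$. Let $\pi$ be a block system with $\ov(S)\le K|S|$ whenever $|S|\le MRK$. Then every feasible $R$-rule that always has $|I_a|\le M$ satisfies
\[
\E|I_a|=O\big(R\log(RK)\cdot B/D\big),
\]
with an absolute implied constant.
\end{theorem}

\subsection{Decision Times and Entropy}
Let $\eps=1/(RK)$. Let $\cF_s(a)$ be the $\sigma$-algebra generated by the labels at distance less than $s$ from $a$, so that $\cF_0(a)$ is trivial. The \emph{decision time} of $u\in[m]$ at $a$ is the first $s\ge0$ with $\Pr(u\in I_a\mid\cF_s(a))\ge\eps$. Every element of $I_a$ has decision time at most $R$.

Fix $t\in\{0,\dots,R\}$, and let $J_a$ consist of the elements of $I_a$ with decision time $t$. This is again a feasible $R$-rule. Our goal is to bound $\mu=\E|J_a|$, and we assume $\mu\ge B/D$ until the end of the section.

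Fix a node $a$ and let $y^s_u=\Pr(u\in J_a\mid\cF_s(a))$. Whether the decision time equals $s$ is determined by $\cF_s(a)$. Hence
\begin{equation}\label{eq:y}
y^s_u\le\eps\ \text{ for }s<t,\qquad y^t_u\in\{0\}\cup[\eps,1],\qquad \sum_uy^s_u\le M,\qquad \E\sum_uy^s_u=\mu .
\end{equation}
Let $h(x)=x\ln x$ and $\Gamma_s=\E\sum_uh(y^s_u)\le0$. Then
\begin{equation}\label{eq:Gamma}
\Gamma_0\ge\mu\ln(\mu/m)\ge-K\mu,\qquad \Gamma_t\ge-\mu\ln(1/\eps),\qquad \Gamma_R=\Gamma_{R+1}=0 .
\end{equation}
The first bound uses Jensen's inequality and $\mu\ge1/D$. The second uses \eqref{eq:y}.

Now consider the edge $ab$ of direction $i$. We mostly suppress $i$ in the notation. Let $\cE_s$ be generated by $\cF_s(a)$ and $\cF_s(b)$, so that $\cF_s(a)\subseteq\cE_s\subseteq\cF_{s+1}(a)$. Passing from $\cE_s$ to $\cE_{s+1}$ reveals two independent layers of labels, one on each side of the edge. Revealing only the layer on the side of $a$ gives $\cF_{s+1}(a)$, and revealing only the other one gives $\cF_{s+1}(b)$. Define
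\[
x^s_u=\Pr(u\in J_a\mid\cE_s),\qquad \lambda_{i,s}=\E\sum_u\big(h(x^s_u)-h(y^s_u)\big)\ge0 .
\]
A hat denotes the same quantity with the roles of $a$ and $b$ exchanged. For example, $\hat y^s_v=\Pr(v\in J_b\mid\cF_s(b))$. An automorphism of $\T$ exchanges $a$ and $b$, so hats do not change distributions.

\begin{lemma}\label{lem:share}
For every $s\ge0$ we have $\sum_{i}\lambda_{i,s}\le\Gamma_{s+1}-\Gamma_s$.
\end{lemma}
\begin{proof}
For $s=0$ the left side is zero, and the right side is nonnegative by Jensen's inequality. For $s\ge1$, condition on $\cF_s(a)$. Let $X_i$ be the labels at distance exactly $s$ from $a$ in the branch of direction $i$. Then $y^{s+1}_u$ is a function of the independent variables $X_1,\dots,X_D$. Its mean is $y^s_u$, and its expectation given $X_i$ is the value $x^s_u$ for direction $i$. Apply Lemma~\ref{lem:ent}, sum over $u$, and take expectations.
\end{proof}

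Let $\delta(x,y)=x\ln(x/y)-x+y\ge0$, with $\delta(0,0)=0$. Since $\E[x^s_u\mid\cF_s(a)]=y^s_u$, we have $\lambda_{i,s}=\E\sum_u\delta(x^s_u,y^s_u)$. For $x\le y$, Taylor's theorem gives $\delta(x,y)\ge(y-x)^2/(2y)$. By the AM--GM inequality, all $x,y\ge0$ and $\eta>0$ therefore satisfy
\begin{equation}\label{eq:delta}
x\ge(1-\eta)y-\frac{\delta(x,y)}{2\eta}.
\end{equation}

\subsection{Conflicts Survive until the Decision Time}
For $\beta\in[B]$, let $W^s_\beta$ be the sum of $y^s_u$ over the block $\pi_i^{-1}(\beta)$. Let $Z_\beta$ be the maximum of $y^t_u$ over this block, or zero if the block is empty. For $0\le s\le t$, we define truncated weights and the \emph{conflict} in direction $i$ by
\[
U^s_\beta=\begin{cases}\min\{W^s_\beta,2\eps\}&\text{if }s<t,\\ \min\{W^t_\beta,2Z_\beta\}&\text{if }s=t,\end{cases}
\qquad\qquad C_{i,s}=\E\sum_\beta U^s_\beta\hat U^s_\beta .
\]

\begin{lemma}\label{lem:trunc}
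For $0\le s\le t$ we have $\E\sum_i\sum_\beta(W^s_\beta-U^s_\beta)\le K\mu$.
\end{lemma}
\begin{proof}
We fix the labels and bound the sum by $K\sum_uy^s_u$.

Let $s<t$. By \eqref{eq:y}, the vector $y^s/\eps$ lies in $[0,1]^m$, and its entries sum to at most the integer $M/\eps=MRK$. So it is the expected indicator vector of a random set $S$ that always has size at most $MRK$. By Jensen's inequality, $(W^s_\beta-2\eps)^+\le\eps\,\E_S(|S\cap\pi_i^{-1}(\beta)|-2)^+$. Summing over $i$ and $\beta$ gives at most $\eps K\,\E_S|S|=K\sum_uy^s_u$.

Let $s=t$. By \eqref{eq:y}, the sets $S_\theta=\{u:y^t_u>\theta\}$ for $\theta\ge0$ have size at most $MRK$. We have $W^t_\beta-2Z_\beta=\int_0^{Z_\beta}(|S_\theta\cap\pi_i^{-1}(\beta)|-2)\,d\theta$. So the sum is at most $\int_0^1\ov(S_\theta)\,d\theta\le K\int_0^1|S_\theta|\,d\theta=K\sum_uy^t_u$.
\end{proof}

\begin{lemma}\label{lem:before}
$\sum_iC_{i,t}\ge D\mu^2/(8B)-12\mu$.
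\end{lemma}
\begin{proof}
The values $U^0_\beta=\hat U^0_\beta$ are deterministic. By Lemma~\ref{lem:trunc}, their sum over the $DB$ pairs $(i,\beta)$ is at least $(D-K)\mu\ge D\mu/2$. By Cauchy--Schwarz, $\sum_iC_{i,0}\ge D\mu^2/(4B)$.

Let $s<t$ and $\eta=1/(4R)$. We have $\E[W^{s+1}_\beta\mid\cE_s]=\sum_{u\in\pi_i^{-1}(\beta)}x^s_u$. So \eqref{eq:delta} and $W^s_\beta\ge U^s_\beta$ give
\[
\E[U^{s+1}_\beta\mid\cE_s]\ge\big((1-\eta)U^s_\beta-e_\beta\big)^+,\quad\text{where }\
e_\beta=2R\!\!\sum_{u\in\pi_i^{-1}(\beta)}\!\!\delta(x^s_u,y^s_u)+\E[W^{s+1}_\beta-U^{s+1}_\beta\mid\cE_s].
\]
The same holds with hats. Given $\cE_s$, the variables $U^{s+1}_\beta$ and $\hat U^{s+1}_\beta$ are independent. For $z,\hat z\in[0,2\eps]$ and $e,\hat e\ge0$ we have $(z-e)^+(\hat z-\hat e)^+\ge z\hat z-2\eps(e+\hat e)$. Hence
\[
C_{i,s+1}\ge(1-\eta)^2C_{i,s}-4\eps\,\E\sum_\beta e_\beta .
\]
By Lemmas~\ref{lem:share} and~\ref{lem:trunc}, $\sum_i\E\sum_\beta e_\beta\le2R(\Gamma_{s+1}-\Gamma_s)+K\mu$. By \eqref{eq:Gamma}, the sum of this over $s<t$ is at most $3RK\mu=3\mu/\eps$. Iterating the inequality and using $(1-\eta)^{2t}\ge1/2$ proves the lemma.
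\end{proof}

\subsection{Few Conflicts Are Resolved after the Decision Time}
\begin{lemma}\label{lem:after}
$\sum_iC_{i,t}\le1312\,\mu\ln(1/\eps)$.
\end{lemma}
\begin{proof}
Fix $i$. For each nonempty block of $\pi_i$, pair its first element $u$ that attains $Z_\beta$ with its first element $v$ that attains $\hat Z_\beta$. The set $\cM$ of these pairs $(u,v)$ is determined by $\cE_t$. Each element of $[m]$ occurs at most once in each coordinate, and
\begin{equation}\label{eq:match}
C_{i,t}\le4\,\E\sum_{(u,v)\in\cM}y^t_u\hat y^t_v .
\end{equation}

Let $F(x,z)=(x+x^2)(z+z^2)$. The function $F(x,z)+41h(z)$ is convex on $[0,1]^2$. Indeed, in the interior its Hessian has diagonal entries at least $2z$ and $41/z$, and off-diagonal entries in $[1,9]$. By symmetry, $F(x,z)+41h(x)$ is convex as well. For $t\le s\le R$ let
\[
\Phi_s=\E\sum_{(u,v)\in\cM}F(x^s_u,\hat x^s_v).
\]
The values $x^R_u$ and $\hat x^R_v$ are the indicators of $u\in J_a$ and $v\in J_b$. Since $\pi_i(u)=\pi_i(v)$, feasibility gives $\Phi_R=0$.

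Let $t\le s<R$ and $z_v=\Pr(v\in J_b\mid\cF_{s+1}(a))$. Along $\cE_s\subseteq\cF_{s+1}(a)\subseteq\cE_{s+1}$, the three points
\[
(x^s_u,\hat x^s_v),\qquad (y^{s+1}_u,z_v),\qquad (x^{s+1}_u,\hat x^{s+1}_v)
\]
form a martingale. We apply Jensen's inequality with the first convex function to the first step, and with the second one to the second step:
\begin{align*}
F(x^s_u,\hat x^s_v)&\le\E[F(y^{s+1}_u,z_v)\mid\cE_s]+41\,\E[h(z_v)-h(\hat x^s_v)\mid\cE_s],\\
F(y^{s+1}_u,z_v)&\le\E[F(x^{s+1}_u,\hat x^{s+1}_v)\mid\cF_{s+1}(a)]+41\,\E[h(x^{s+1}_u)-h(y^{s+1}_u)\mid\cF_{s+1}(a)].
\end{align*}
The last term of each line is nonnegative. So its sum over $\cM$ is at most its sum over all $v\in[m]$ or all $u\in[m]$, respectively. As $\cM$ is determined by $\cE_s$, we get
\[
\Phi_s\le\Phi_{s+1}+41\,\E\sum_v\big(h(z_v)-h(\hat x^s_v)\big)+41\lambda_{i,s+1}.
\]
To bound the middle term, condition on $\cE_s$. Then $\hat x^{s+1}_v$ is a function of the two independent new layers. Its mean is $\hat x^s_v$, and its expectations given one of the layers are $z_v$ and $\hat y^{s+1}_v$. Lemma~\ref{lem:ent} rearranges to
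\[
\E[h(z_v)-h(\hat x^s_v)]\le\E[h(\hat x^{s+1}_v)-h(\hat y^{s+1}_v)].
\]
The right side sums over $v$ to $\lambda_{i,s+1}$. Thus $\Phi_s\le\Phi_{s+1}+82\lambda_{i,s+1}$, and so $\Phi_t\le82\sum_{s=t+1}^R\lambda_{i,s}$.

Finally, \eqref{eq:delta} with $\eta=1/2$ reads $y\le2x+2\delta(x,y)$. Applying it twice, to numbers in $[0,1]$, gives
\[
y^t_u\hat y^t_v\le4x^t_u\hat x^t_v+2\delta(x^t_u,y^t_u)+4\delta(\hat x^t_v,\hat y^t_v).
\]
With \eqref{eq:match} and $xz\le F(x,z)$, this yields $C_{i,t}\le16\Phi_t+24\lambda_{i,t}\le1312\sum_{s=t}^R\lambda_{i,s}$. By Lemma~\ref{lem:share} and \eqref{eq:Gamma}, we have $\sum_i\sum_{s=t}^R\lambda_{i,s}\le-\Gamma_t\le\mu\ln(1/\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
For each $t$, either $\mu<B/D$, or Lemmas~\ref{lem:before} and~\ref{lem:after} give $\mu\le8\,(12+1312\ln(RK))\,B/D$. Sum over the $R+1$ values of $t$.
\end{proof}

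\begin{remark}\label{rem:tree}
For $m=B=M=1$ and $D=\Delta$, a feasible rule is a local independent set of the $\Delta$-regular tree. Together with Lemma~\ref{lem:pipe}, Theorem~\ref{thm:density} shows that the largest density achievable there in $r$ rounds is $\Theta(r\log\log\Delta/\Delta)$. This holds for $C\log\log\Delta\le r\le\log\Delta/\log\log\Delta$, where $C$ is a constant.
\end{remark}

\section{Applications: Lower Bounds for Coloring and MIS}\label{sec:lower}
Let $\Delta$ be sufficiently large, and set
\[
\ell=\lceil\log\Delta\rceil,\qquad m=\Delta^6,\qquad D=\ell^8,\qquad B=4D\Delta^5,\qquad M=60\ell\Delta^5,\qquad K=10\ell .
\]

\subsection{Constructing the Clouds}
\begin{lemma}\label{lem:gadget}
There are a block system $\pi$ and a graph $Q$ on $[m]$ with the following properties.
\begin{enumerate}
\item $Q$ is triangle-free with maximum degree at most $\Delta/2$. Every block is independent in $Q$ and has at most $\Delta/(2D)$ elements.
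\item The independence number of $Q$ is at most $M$.
\item $\ov(S)\le K|S|$ whenever $|S|\le B/\sqrt D$.
\item Let $\sigma=\ell\Delta^5/4$. Let $S\subseteq[m]$ and $A_1,\dots,A_D\subseteq[B]$ satisfy $|S|\le\sigma$, $|A_i|\le M$, and $\sum_i|A_i|\le D\sigma$. Then some $u\notin S$ has no $Q$-neighbor in $S$ and satisfies $\pi_i(u)\notin A_i$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose all values $\pi_i(u)$ uniformly and independently. Let $Q_0$ contain each possible edge independently with probability $p=1/(4\Delta^5)$. Obtain $Q$ from $Q_0$ by deleting every edge that lies in a triangle or inside a block. We show that each property holds with probability $1-o(1)$.

(1) The expected degrees are at most $\Delta/4$, and the expected block sizes are $\Delta/(4D)$. Apply the Chernoff bound and a union bound.

(2) The probability that $Q_0$ has an independent set of size $s$ is at most $(me^{-p(s-1)/2})^s$, which is $o(1)$ for $s=50\ell\Delta^5$. The expected number of deleted edges is at most $(mp)^3+m^2pD/B\le\Delta^3$. So with probability $1-o(1)$, at most $\Delta^4$ edges are deleted. Each deletion increases the independence number by at most one.

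(3) Fix $S$ of size $s\le B/\sqrt D$, and let $X=|S\cap\pi_i^{-1}(\beta)|$. Then
\[
\E\big[2^{(X-2)^+}\big]\le1+\sum_{j\ge3}\frac{2^{j-2}(s/B)^j}{j!}\le1+(s/B)^3 .
\]
By Lemma~\ref{lem:conc} and the independence of the maps $\pi_i$, we get $\E[2^{\ov(S)}]\le\exp(DB(s/B)^3)\le e^s$. By Markov's inequality and a union bound, the property fails with probability at most $\sum_{s\ge1}(em2^{-K})^s=o(1)$.

(4) Deleting edges only helps, so consider $Q_0$. Fix $S$ and the sets $A_i$, and note that $|A_i|\le B/2$. Each $u\notin S$ independently has the required properties with probability
\[
(1-p)^{|S|}\prod_i\Big(1-\frac{|A_i|}{B}\Big)\ge\exp\Big(-2p\sigma-\frac{2D\sigma}{B}\Big)=e^{-\ell/4}\ge\Delta^{-1/2}.
\]
So no such $u$ exists with probability at most $\exp(-\Delta^{5.5}/2)$. The number of choices for the sets is at most $(m+1)^\sigma2^{DB}=\exp(\Delta^5\poly\ell)$.
\end{proof}

\subsection{From Algorithms to Rules}
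\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\gamma=\lfloor\log\Delta/(10\log\ell)\rfloor$. By Lemma~\ref{lem:girth}, there is a bipartite skeleton $H$ with girth at least $\gamma$ and at most $8D^\gamma\le\Delta$ nodes. Let $G=G(H,Q,\pi)$, with $Q$ and $\pi$ from Lemma~\ref{lem:gadget}. It has at most $\Delta^7$ nodes, and its degrees are at most $\Delta/2+D\cdot\Delta/(2D)=\Delta$.

The graph $G$ is triangle-free. A triangle cannot lie in one cloud, and it cannot meet three clouds because $H$ is bipartite. If two nodes of a cloud have a common neighbor in another cloud, then they share a block and are not adjacent. Adding a disjoint star and isolated nodes gives an input with exactly $n$ nodes and maximum degree exactly $\Delta$.

\myparagraph{The rule.} Let $R=T+2$. If $R>\gamma/2$, both claims hold for small $c'$, so assume $R\le\gamma/2$. Give each node of $G$ an independent uniform ID in $[n]$. These IDs are distinct with probability at least $1-1/\Delta$, and then the added nodes can take the unused ones. So the algorithm succeeds on $G$ with probability at least $1/3$. On views with repeated IDs, we extend the algorithm in an arbitrary fixed way. The node $(a,u)$ numbers its ports by the directions and second coordinates of its neighbors, in a way that does not depend on $a$. The label of a cloud consists of the IDs and random bits of its nodes.

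For an output value $\chi$, let $I^\chi$ be the set of nodes that output $\chi$ and have no neighbor that outputs $\chi$. This set is always independent. Its part $I^\chi_a$ in cloud $a$ is a fixed function of the labels within distance $T+1$ of $a$. Running the same procedure on $G(\T,Q,\pi)$ therefore gives a feasible $R$-rule with $|I^\chi_a|\le M$. Since $H$ has girth at least $2R$, the set $I^\chi_a$ has the same distribution over $H$ as over $\T$.

As $R\le\ell$, we have $MRK\le600\ell^3\Delta^5\le B/\sqrt D$. Also $\ln(mD)\le K\le D/2$. So Theorem~\ref{thm:density} applies and gives
\begin{equation}\label{eq:final}
\E|I^\chi_a|=O(R\log\log\Delta\cdot\Delta^5).
\end{equation}

\myparagraph{Coloring.} If the coloring is proper, the sets $I^\chi$ cover $G$. So some color $\chi$ has $\E|I^\chi_a|\ge\frac m3\cdot\frac k\Delta=k\Delta^5/3$. By \eqref{eq:final}, $R=\Omega(k/\log\log\Delta)$.

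\myparagraph{MIS.} Let $I$ be an MIS of $G$, and let $b_1,\dots,b_D$ be the neighbors of $a$ in $H$, ordered by direction. If both $|I_a|\le\sigma$ and $\sum_i|I_{b_i}|\le D\sigma$ held, then property 4 with $S=I_a$ and $A_i=\pi_i(I_{b_i})$ would give an undominated node. Hence $|I_a|+\frac1D\sum_i|I_{b_i}|>\sigma$ for every $a$. Averaging over $a$ shows that $I$ has more than $\sigma/2$ nodes per cloud on average. Thus the output value ``in the MIS'' has $\E|I^\chi_a|\ge\sigma/6=\ell\Delta^5/24$. By \eqref{eq:final}, $R=\Omega(\log\Delta/\log\log\Delta)$.
\end{proof}

\appendix
\section{Supplementary Results}\label{app}
\subsection*{Concentration and Entropy}
\begin{lemma}\label{lem:conc}
\begin{enumerate}
\item (Chernoff) If $X$ is a sum of independent indicators with $\E[X]\le\mu$, then $\Pr(X\ge2\mu)\le e^{-\mu/3}$, and $\Pr(X\ge x)\le2^{-x}$ for $x\ge6\mu$.
\item (Hoeffding) If $X$ is a sum of $g$ independent variables in $[0,b]$, then $\Pr(X\ge\E[X]+x)\le\exp(-2x^2/(gb^2))$ for $x\ge0$.
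\item (Negative association \cite{DR98}) If balls are thrown independently into bins, with resulting loads $X_\beta$, and $f\ge0$ is nondecreasing, then $\E\prod_\beta f(X_\beta)\le\prod_\beta\E f(X_\beta)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[superadditivity of entropy]\label{lem:ent}
Let $f\ge0$ be a bounded function of independent variables $X_1,\dots,X_r$, and write $\Ent(f)=\E[f\ln f]-\E[f]\ln\E[f]$. Then $\sum_i\Ent(\E[f\mid X_i])\le\Ent(f)$.
\end{lemma}
This is standard. If $\E[f]=1$ and $P$ is the distribution with density $f$, then the difference of the two sides is the relative entropy of $P$ with respect to the product of its marginals. The general case follows by scaling.

\subsection*{Coloring Subroutines}
\begin{theorem}[\cite{Lin92,HKMT21}]\label{thm:greedy}
In \CONGEST, a graph with at most $n$ nodes and maximum degree at most $\Delta$ can be colored deterministically with $O(\Delta^2)$ colors in $O(\log^*n)$ rounds, and w.h.p.\ with $\Delta+1$ colors in $O(\log^5\log n)$ rounds.
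\end{theorem}

\begin{theorem}[\cite{PS15,GHK18,RG20}]\label{thm:det}
A deterministic \LOCAL algorithm colors triangle-free graphs with maximum degree at most $\Delta$ and distinct IDs in $[N]$ with $O(\Delta/\log\Delta)$ colors in $\poly\log N$ rounds.
\end{theorem}
This is the algorithm of \cite{PS15} combined with the derandomization of polylogarithmic-round algorithms for locally checkable problems in \cite{GHK18,RG20}.

\subsection*{Network Decomposition}
\begin{theorem}[\cite{MU21}, see also Section 6.1 of \cite{HMP24}]\label{thm:nd}
Let $h\ge1$. Suppose all components of a graph have at most $N$ nodes, and IDs have $O(N)$ bits and fit in a message. In $\poly(h,\log N)$ deterministic rounds of \CONGEST, one can partition the nodes into clusters and the clusters into $O(\log N)$ classes, such that clusters of the same class are at distance more than $h$. The bound on the number of classes does not depend on $h$. Each cluster is connected by a Steiner tree of radius $\poly(h,\log N)$, and each edge lies in at most $\poly(h,\log N)$ of these trees.
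\end{theorem}

\subsection*{Skeletons of Large Girth}
\begin{lemma}\label{lem:girth}
For $D,\gamma\ge3$ there is a bipartite $D$-regular skeleton with girth at least $\gamma$ and at most $8D^\gamma$ nodes.
\end{lemma}
Erd\H{o}s and Sachs \cite{ES63} give a $D$-regular graph of girth at least $\gamma$ with at most $4D^\gamma$ nodes. Its bipartite double cover has no shorter cycles, and it has a proper $D$-edge-coloring by K\H{o}nig's theorem.

\end{document}
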